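\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{recollection}[equation]{Recollection}
\newtheorem{construction}[equation]{Construction}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\newtheorem{warning}[equation]{Warning}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Spc}{\mathbf{Spc}}
\newcommand{\Sph}[1]{\mathrm{S}^{#1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
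\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\aut}{aut}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator*{\colim}{colim}

\title[Moore's conjecture modulo Gottlieb groups]{On Moore's conjecture, Gottlieb groups, \& the orders of Whitehead products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Moore conjectured that a simply connected finite complex $X$ is rationally elliptic exactly when its homotopy groups have an exponent at every prime.
This was recently shown to fail at every prime.
We prove that it becomes true, with a uniform exponent, modulo the Gottlieb groups: $X$ is rationally elliptic if and only if there is an integer $e$ such that, for every prime $p$, the $p$-primary torsion of $\pi_*(X)/G_*(X)$ is annihilated by $p^e$.
The same criterion holds for the subgroup generated by Whitehead products.
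When $X$ is elliptic, we show moreover that the $p^e$-th power map on an iterated loop space of $X_{(p)}$ lifts to the space of self-equivalences of $X$.
These results come from an exponent theorem for the monodromy of a fibration with a section, which we prove by rationally approximating the fiberwise loop space by local systems of finite complexes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Theorems of James and Toda show that, for every prime $p$, the $p$-primary torsion in the homotopy groups of $\Sph{2k+1}$ is annihilated by $p^{2k}$.
Moore proposed a far-reaching generalization \cite{Selick}.
Call a simply connected finite complex $X$ \emph{elliptic} if $\pi_*(X)\otimes\QQ$ is finite-dimensional, and \emph{hyperbolic} otherwise.
Moore's conjecture asserts that $X$ is elliptic if and only if $X$ has a homotopy exponent at every prime, if and only if $X$ has one at some prime.

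Long proved that finite H-spaces have exponents at all primes (see \cite{Stanley}), and Cohen, Moore, and Neisendorfer treated odd-primary Moore spaces \cite{CMN}.
For a general elliptic complex $X$, McGibbon and Wilkerson \cite{MW} showed that away from finitely many primes, $\Omega X$ is a finite product of odd spheres and loop spaces of odd spheres.
So $X$ has an exponent at almost all primes.
At the remaining primes the conjecture is false.
Ionin, Kuzminskiy, Mikhailov, and Semidetnov \cite{IKMS} found a counterexample at $3$, and Huang, Li, Wu, and Yang \cite{HLWY} found one at every prime.

This leaves open the problem that the conjecture was meant to answer: what does ellipticity say about the torsion in $\pi_*(X)$ when no primes are excluded?
We give an answer in terms of the \emph{Gottlieb groups} \cite{Gottlieb}.
The group $G_n(X)\subset\pi_n(X)$ consists of the classes $\alpha$ for which $(\alpha,\mathrm{id})\colon \Sph{n}\vee X\to X$ extends over $\Sph{n}\times X$.
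Such a class has trivial Whitehead product with every other class.

\begin{theorem}[Moore's conjecture modulo Gottlieb groups; \S\ref{subsec:hyperbolic}]\label{intro:main}
For a simply connected finite complex $X$, the following are equivalent:
\begin{enumerate}[\upshape (1)]
\item $X$ is elliptic.
\item There is an integer $e\geq 0$ such that, for every prime $p$, the $p$-primary torsion of $\pi_*(X)/G_*(X)$ is annihilated by $p^e$.
\item There is an integer $e\geq 0$ such that, for every prime $p$, the $p$-primary torsion of the subgroup of $\pi_*(X)$ generated by Whitehead products is annihilated by $p^e$.
\end{enumerate}
\end{theorem}

\noindent Thus an elliptic complex can only fail to have an exponent because its Gottlieb groups do.

Write $\aut(X)$ for the identity component of $\Map(X,X)$, so that $G_*(X)$ is the image of the evaluation map $\pi_*\aut(X)\to\pi_*(X)$.
The implication (1)$\Rightarrow$(2) holds on the level of spaces.

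\begin{theorem}[Corollary \ref{cor:lift}]\label{intro:lift}
Let $X$ be an elliptic complex.
There are integers $e$ and $N$ such that, for every prime $p$, the $p^e$-th power map on $\Omega^N X_{(p)}$ factors through the evaluation map
\begin{equation*}
\Omega^N\aut(X)_{(p)}\to\Omega^N X_{(p)}.
\end{equation*}
\end{theorem}

As an application, we show that in high degrees all components of a mapping space $\Map(A,X)$ have the same homotopy groups up to bounded torsion (Corollary \ref{cor:components}).

Two cases of these exponent bounds need no new ideas.
At almost all primes they follow from the theorem of McGibbon and Wilkerson.
If $X$ is rationally contractible, they follow from a spectral sequence argument (Example \ref{ex:torsion}).
The difficulty lies in treating a complex with nontrivial rational homotopy at a small prime, where there is no decomposition of $\Omega X$ to appeal to and $X$ need not have an exponent.
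We study instead the conjugation action of $\Omega X$ on the pointed space $X$.
This is the monodromy of the fibration $X\times X\to X$ with its diagonal section, and our argument applies to much more general fibrations.

\begin{theorem}[Monodromy Theorem; Theorem \ref{thm:monodromy}]\label{intro:monodromy}
Consider a fibration with a section over a simply connected finite complex $B$.
Assume that the fiber $Y$ is simply connected and that $\pi_n(Y)\otimes\QQ=0$ for $n\gg0$.
Let $f\colon A\to Y$ be a pointed map from a connected finite complex.
Then there are integers $e$ and $N$ such that, for all primes $p$ and all $n\geq N$, the homomorphism
\begin{equation*}
\pi_n(\Omega B)_{(p)}\to\pi_n(\Map_*(A,Y),f)_{(p)}
\end{equation*}
given by monodromy is annihilated by $p^e$.
\end{theorem}

\noindent Here $B$ may be hyperbolic, and nothing is assumed about the torsion in $Y$.

The proof builds on the principle behind the work of Long and Stanley \cite{Stanley}: a map from a finite complex to a loop space has an exponent on homotopy groups.
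This does not apply to monodromy, because $\Omega B$ is not finite.
We extend the principle to finite limits of finite complexes.
We then show that, after changing $A$ and $Y$ by rational equivalences, monodromy factors through such a limit.

We do not decide which elliptic complexes have exponents.
In particular, the case of the mod $2$ Moore space remains open.
Our proof that (2) or (3) implies (1) uses that $e$ is independent of $p$, and we do not know whether a bound at a single prime forces $X$ to be elliptic.

\subsection{Linear overview}

Section \ref{sec:bounded} introduces \emph{bounded} maps, our bookkeeping device for exponents, and establishes their basic properties.
Section \ref{sec:locfin} proves Theorem \ref{intro:monodromy} when the fiberwise loop space is a filtered colimit of local systems of finite complexes.
It also shows that this condition is preserved by attaching cells.
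In \S\ref{sec:approx} we show that every fibration as in Theorem \ref{intro:monodromy} receives a rational equivalence from one satisfying this condition.
Section \ref{sec:exponents} completes the proofs of the three theorems above.

\subsection{Notation \& background}

We work in the $\infty$-category $\Spc$ of spaces, so limits and colimits are homotopy limits and colimits.
A space is \emph{finite} if it has the homotopy type of a finite CW complex.
Chain complexes are graded homologically.

\begin{notation}
For pointed spaces $Y$ and $Z$ and an integer $n\geq2$, write $\pi_n(Y;Z)$ for the abelian group $[\Sigma^nZ,Y]$.
If $Z$ is finite and $Y$ is nilpotent, then $\pi_n(Y;Z)_{(p)}\cong\pi_n(Y_{(p)};Z)$.
\end{notation}

\begin{notation}
Throughout, $B$ is a simply connected finite space with basepoint $b$, and $\Loc(B)=\Fun(B,\Spc)$ is the $\infty$-topos of \emph{local systems} of spaces on $B$.
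Limits and colimits in $\Loc(B)$ are computed fiberwise, and pointed objects correspond to fibrations with a section.
For $E\in\Loc(B)$, we call $E_b$ the \emph{fiber} of $E$, and write $\Gamma(E)=\lim_B E$ for the space of sections.
Since $B$ is finite, $\Gamma$ preserves filtered colimits.

The functor $E\mapsto E_b$ is corepresented by the local system $P$ of paths starting at $b$.
So a point $x\in E_b$ determines a map $P\to E$, and hence a pointed map
\begin{equation*}
o_x\colon\Omega B\to(E_b,x).
\end{equation*}
We call $o_x$ the \emph{orbit map} of $x$.
It is natural in the pair $(E,x)$, and it is the connecting map of the fibration classified by $E$.
\end{notation}

\begin{recollection}\label{rec:rational}
We use the following facts about rationalization.
\begin{enumerate}[(1)]
\item Rationalization of nilpotent groups is exact.
If a homomorphism of nilpotent groups is rationally surjective, then every element of the target has a positive power in the image \cite[Chapter I]{HMR}.
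\item If $T$ is a pointed connected finite space and $H$ is a connected loop space, then $[T,H]$ is a nilpotent group with rationalization $[T,H_\QQ]$ \cite[Chapter II]{HMR}.
\item If $K\in\Loc(B)_*$ has simply connected fiber, then the basepoint component of $\Gamma(K)$ is nilpotent, and $\Gamma(K)\to\Gamma(K_\QQ)$ rationalizes $\pi_n$ for every $n\geq1$ \cite{Moller}.
Here $K_\QQ$ is the fiberwise rationalization.
\end{enumerate}
\end{recollection}

\section{Bounded maps}\label{sec:bounded}

This section contains the three exponent estimates that we need.
They concern finite approximations to a loop space (Proposition \ref{prop:stage}), finite limits (Lemma \ref{lem:limits}), and rational equivalences of finite complexes (Lemma \ref{lem:source}).

\subsection{Definition \& examples}

\begin{definition}
A map of pointed spaces $Y\to Y'$ is \emph{bounded} if there are integers $e\geq0$ and $N\geq2$ such that $p^e$ annihilates the image of
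\begin{equation*}
\pi_n(Y;Z)_{(p)}\to\pi_n(Y';Z)_{(p)}
\end{equation*}
for every prime $p$, every pointed finite space $Z$, and every $n\geq N$.
A pointed space is \emph{bounded} if its identity map is.
\end{definition}

\begin{remark}\label{rem:formal}
A composite is bounded as soon as one of its factors is.
If $gf$ is bounded and the fiber of $g$ is bounded, then $f$ is bounded, by the long exact sequence of $g$.
Similarly, if two spaces in a fiber sequence are bounded, then so is the third.

The $p$-adic valuation of a positive integer $m$ is at most $\log_2m$.
So it would not change the definition to replace $p^e$ by $mp^e$ for a fixed $m$.
\end{remark}

\begin{example}\label{ex:spheres}
The geometric form of the theorems of James and Toda says that, localized at any prime $p$, the $p^2$-th power map on $\Omega^3\Sph{2k+1}$ factors through $\Omega\Sph{2k-1}$ \cite[Chapter 5]{Neisendorfer}.
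By induction, $p^{2k}$ annihilates $\pi_n(\Sph{2k+1};Z)_{(p)}$ for $n\geq2k+2$.
So odd spheres are bounded.
By Remark \ref{rem:formal}, so are unitary groups, complex Grassmannians, and finite products of these.
\end{example}

\subsection{Maps from finite complexes to loop spaces}

The next lemma is our version of the argument of Long and Stanley.
We need the intermediate space $T$ to be finite.

\begin{lemma}\label{lem:power}
Let $f\colon K\to H$ be a pointed map from a connected finite space to a connected loop space.
Then for some $m\geq1$, the power $f^m\in[K,H]$ factors through a bounded finite space $T$.
\end{lemma}

\begin{proof}
Every class in $\widetilde{\mathrm{KU}}{}^0(K)$ is represented by a map to a finite Grassmannian, and every class in $\mathrm{KU}^{-1}(K)$ by a map to a unitary group.
The Chern character is a rational isomorphism.
So there are a finite product $T$ of Grassmannians and unitary groups and a pointed map $g\colon K\to T$ that is surjective on rational cohomology.
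The space $T$ is bounded by Example \ref{ex:spheres}.

As a space, $H_\QQ$ is a product of rational Eilenberg--MacLane spaces, so $g^*\colon[T,H_\QQ]\to[K,H_\QQ]$ is surjective.
By Recollection \ref{rec:rational}, a positive power of $f$ lies in the image of $g^*\colon[T,H]\to[K,H]$.
\end{proof}

\begin{prop}\label{prop:stage}
Let $\{K_\lambda\}$ be a filtered diagram of pointed finite spaces whose colimit $H$ is equivalent to a connected loop space.
Then for each $\lambda$ there is a morphism $\lambda\to\lambda'$ such that $K_\lambda\to K_{\lambda'}$ is bounded.
\end{prop}

\begin{proof}
Since $H$ is connected, we may take its basepoint to be the unit.
Let $K$ be the basepoint component of $K_\lambda$, and let $f\colon K\to H$ be the canonical map.
Choose $m$ and $g\colon K\to T$ as in Lemma \ref{lem:power}, with $f^m\simeq hg$.
Let $L$ be the colimit of the diagram of pointed finite spaces
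\begin{equation*}
K\xleftarrow{\ \nabla\ }K^{\vee m}\longrightarrow K^{\times m}\xleftarrow{\ \Delta\ }K\xrightarrow{\ g\ }T,
\end{equation*}
and let $i\colon K\to L$ be the map from the leftmost term.
The maps $f$ and $h$, together with the product $K^{\times m}\to H$ of $m$ copies of $f$, define a factorization of $f$ through $i$.

For $\alpha\in\pi_n(K;Z)$, the class $\Delta_*\alpha$ is the sum of the images of $\alpha$ under the $m$ coordinate inclusions.
Hence $m\,i_*\alpha$ is the image of $g_*\alpha\in\pi_n(T;Z)$.
Since $T$ is bounded, so is $i$.
Finally, since $K$ and $L$ are finite, there is a morphism $\lambda\to\lambda'$ such that $K\to K_{\lambda'}$ factors through $i$ up to pointed homotopy.
\end{proof}

\subsection{Finite limits \& mapping spaces}

\begin{lemma}\label{lem:limits}
Let $I$ be a finite poset whose nerve has dimension $\ell$, and let
\begin{equation*}
D_0\to D_1\to\cdots\to D_{\ell+1}
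\end{equation*}
be maps of diagrams $I\to\Spc_*$, each of which is objectwise bounded.
Then $\lim_ID_0\to\lim_ID_{\ell+1}$ is bounded.
\end{lemma}

\begin{proof}
For any $D\colon I\to\Spc_*$, the Bousfield--Kan formula \cite[Chapter XI]{BK} gives a natural tower
\begin{equation*}
\textstyle\lim_ID=\Tot_\ell\to\cdots\to\Tot_0\to\Tot_{-1}=*
\end{equation*}
in which the fiber of $\Tot_s\to\Tot_{s-1}$ is the finite product $\prod_{i_0<\cdots<i_s}\Omega^sD(i_s)$.
Let $F^s\subset\pi_n(\lim_ID;Z)_{(p)}$ be the kernel of the map to $\pi_n(\Tot_{s-1};Z)_{(p)}$.
Then $F^0$ is the whole group, $F^{\ell+1}=0$, and $F^s/F^{s+1}$ is naturally a subquotient of $\prod\pi_{n+s}(D(i_s);Z)_{(p)}$.

Choose $e$ and $N$ that work for all of the finitely many maps $D_r(i)\to D_{r+1}(i)$.
For $n\geq N$, the homomorphism induced by $D_r\to D_{r+1}$ carries $p^eF^s$ into $F^{s+1}$.
So $p^{e(\ell+1)}$ annihilates the image of the composite.
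\end{proof}

\begin{lemma}\label{lem:source}
Let $j\colon A'\to A$ be a rational equivalence of pointed simply connected finite spaces, and let $f\colon A\to Y$ be any pointed map.
Then the fiber $\Phi$ of
\begin{equation*}
j^*\colon(\Map_*(A,Y),f)\to(\Map_*(A',Y),fj)
\end{equation*}
is bounded.
\end{lemma}

\begin{proof}
We may assume that $(A,A')$ is a finite CW pair, say of dimension $d$.
Filtering by skeleta gives the Federer spectral sequence \cite{Federer}
\begin{equation*}
E_2^{s,t}=H^s(A,A';\pi_t(Y;Z))\Longrightarrow\pi_{t-s}(\Phi;Z).
\end{equation*}
The coefficients are constant because $A$ is simply connected.
We only use the range $t-s\geq3$, where there are no fringe effects.
The groups $H_*(A,A';\ZZ)$ are finite, hence annihilated by some $m\geq1$.
By the universal coefficient theorem, $m^2$ annihilates each $E_2^{s,t}$.
So $m^{2(d+1)}$ annihilates $\pi_n(\Phi;Z)$ for all $n\geq3$.
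\end{proof}

\begin{example}\label{ex:torsion}
Let $X$ be a rationally contractible simply connected finite complex.
Taking $A'=*$ and $f=\mathrm{id}_X$ shows that $(\Map_*(X,X),\mathrm{id})$ is bounded.
The evaluation fibration embeds $\pi_n(X)/G_n(X)$ into $\pi_{n-1}(\Map_*(X,X),\mathrm{id})$, so $X$ satisfies condition (2) of Theorem \ref{intro:main}.

This argument does not extend to all elliptic complexes.
Let $C$ be one of the rationally contractible counterexamples of \cite{HLWY}, and let $X=\Sph{2}\vee C$.
Then $X$ is elliptic, but $\Map_*(X,X)$ has $\Omega^2X$ as a factor, so it is not bounded.
\end{example}

\section{Locally finite local systems}\label{sec:locfin}

Here we isolate a finiteness condition on a fiberwise loop space that forces monodromy to be bounded.
In \S\ref{subsec:cells} we produce a supply of examples.

\subsection{Local finiteness \& monodromy}

Let $\cC\subset\Loc(B)$ be the full subcategory of local systems with finite fiber.
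It is closed under finite colimits and finite products.
For $C\in\cC$, the functor
\begin{equation*}
\Map(C,E)\simeq\lim_{x\in B}\Map(C_x,E_x)
\end{equation*}
preserves filtered colimits in $E$, since $B$ and each $C_x$ are finite.
So the objects of $\cC$ are compact, and $\Ind(\cC)\to\Loc(B)$ is fully faithful \cite[Proposition 5.3.5.11]{HTT} and preserves colimits.

\begin{definition}
A local system is \emph{locally finite} if it lies in the essential image of $\Ind(\cC)$, that is, if it is a filtered colimit of local systems with finite fiber.
\end{definition}

Locally finite local systems are closed under colimits.
They are closed under finite products, since products distribute over colimits.
They include all constant local systems.

\begin{warning}
Local finiteness is not a condition on the fiber.
For $B=\Sph{3}$, the constant local system $\Omega\Sph{3}$ is locally finite, but the local system of paths $P$ is not.
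Indeed, $P$ is compact, so it would otherwise be a retract of an object of $\cC$.
This is impossible because $\Omega\Sph{3}$ has homology in infinitely many degrees.
\end{warning}

\begin{prop}\label{prop:locfinmonodromy}
Let $K\in\Loc(B)_*$ have simply connected fiber, and assume that $\Omega K$ is locally finite.
Then for every pointed map $f\colon A\to K_b$ from a connected finite space, the orbit map $o_f\colon\Omega B\to\Map_*(A,K_b)$ is bounded.
\end{prop}

We deduce this from a statement about finite limits.

\begin{lemma}\label{lem:orbit}
Let $I$ be a finite poset and $D\colon I\to\Loc(B)$ a diagram.
Assume that each $D(i)$ is locally finite, with fiber equivalent to a connected loop space.
Then the orbit map of every point $x\in\lim_ID_b$ is bounded.
\end{lemma}

\noindent Neither the maps in the diagram nor the monodromy need respect the loop structures.

\begin{proof}
Since $I$ is a finite poset, $\Fun(I,\Ind(\cC))\simeq\Ind(\Fun(I,\cC))$ \cite[Proposition 5.3.5.15]{HTT}.
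So $D$ is a filtered colimit of diagrams $D_\lambda\colon I\to\cC$.
Finite limits commute with filtered colimits, so $x$ lifts to a point $x_0\in\lim_I(D_{\lambda_0})_b$ for some $\lambda_0$.
Restrict to indices under $\lambda_0$.
Then $x_0$ makes $\{(D_\lambda)_b\}$ into a filtered system of diagrams of pointed finite spaces.

Let $\ell$ be the dimension of the nerve of $I$.
Applying Proposition \ref{prop:stage} at each $i\in I$ and using filteredness, we can choose $\lambda_0\to\lambda_1\to\cdots\to\lambda_{\ell+1}$ so that every $(D_{\lambda_r})_b\to(D_{\lambda_{r+1}})_b$ is objectwise bounded.
By naturality, $o_x$ factors as
\begin{equation*}
\Omega B\xrightarrow{\ o_{x_0}\ }\lim_I(D_{\lambda_0})_b\longrightarrow\lim_I(D_{\lambda_{\ell+1}})_b\longrightarrow\lim_ID_b.
\end{equation*}
The middle map is bounded by Lemma \ref{lem:limits}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:locfinmonodromy}]
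Represent $A$ by a finite simplicial complex whose vertex set $V$ contains the basepoint.
Since $A$ is connected, the inclusion $V\to A$ is null, so $f$ extends to a map $\bar f\colon A/V\to K_b$.
As $o_f$ factors through $o_{\bar f}$, it is enough to show that $o_{\bar f}$ is bounded.

For a simplex $\sigma$ of $A$, write $\sigma^0$ for its set of vertices.
Taking colimits over the poset of simplices, we have $A\simeq\colim\sigma$ and $V\simeq\colim\sigma^0$.
Hence $A/V\simeq\colim\sigma/\sigma^0$ in $\Spc_*$, and
\begin{equation*}
\Map_*(A/V,K)\simeq\lim_\sigma\Map_*(\sigma/\sigma^0,K)
\end{equation*}
in $\Loc(B)$.
The space $\sigma/\sigma^0$ is a wedge of $\dim\sigma$ circles, so the term indexed by $\sigma$ is $(\Omega K)^{\times\dim\sigma}$.
This is locally finite and its fiber is a connected loop space, so Lemma \ref{lem:orbit} applies.
\end{proof}

\subsection{Attaching cells}\label{subsec:cells}

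\begin{recollection}\label{rec:splittings}
The following hold in any $\infty$-topos, and in particular in $\Loc(B)$.
\begin{enumerate}[(1)]
\item For pointed objects $K$ and $W$, there is a Hilton--Milnor splitting \cite[\S3]{DH}
\begin{equation*}
\Omega(K\vee W)\simeq\Omega K\times\Omega W\times\Omega\Sigma(\Omega K\wedge\Omega W).
\end{equation*}
\item For a pointed connected object $V$, the object $\Omega\Sigma V$ is the colimit of the James filtration, whose stages are built from $V$ by finite products and pushouts \cite{Brunerie}, \cite[\S5.1]{DH}.
\end{enumerate}
\end{recollection}

\begin{prop}\label{prop:cells}
Let $K\in\Loc(B)_*$ have simply connected fiber, and assume that $\Omega K$ is locally finite.
Let $W$ be a pointed connected space, regarded as a constant local system, and let $K'$ be the cofiber of a pointed map $W\to K$.
Then $K'$ has simply connected fiber and $\Omega K'$ is locally finite.
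\end{prop}

\begin{proof}
The first claim follows from van Kampen's theorem.
For the second, write $K'$ as the geometric realization of the bar construction $[r]\mapsto K\vee W^{\vee r}$.
The loop functor identifies pointed connected spaces with grouplike $\mathbf{E}_1$-spaces, so it preserves geometric realizations of pointed connected spaces \cite[\S5.2.6]{HA}.
It therefore suffices to show that $\Omega(K\vee W')$ is locally finite for every constant pointed connected $W'$.

The local system $\Omega W'$ is constant, hence locally finite.
So $\Omega K\wedge\Omega W'$ is locally finite, and it is connected because $\Omega K$ is.
By Recollection \ref{rec:splittings}(2), $\Omega\Sigma(\Omega K\wedge\Omega W')$ is locally finite.
Now apply Recollection \ref{rec:splittings}(1).
\end{proof}

\section{Rational approximation}\label{sec:approx}

The goal of this section is the following theorem.
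It is the only step in the proof of the Monodromy Theorem that uses the hypothesis on rational homotopy groups.

\begin{theorem}[Approximation Theorem]\label{thm:approx}
Let $Y\in\Loc(B)_*$ have simply connected fiber, and assume that $\pi_n(Y_b)\otimes\QQ=0$ for $n\gg0$.
Then there is a map $K\to Y$ in $\Loc(B)_*$ such that $K_b$ is simply connected, $\Omega K$ is locally finite, and $K_b\to Y_b$ is a rational equivalence.
\end{theorem}

We construct $K$ by attaching constant cells, as in Dror Farjoun's cellular approximation \cite{Farjoun}.
This gives control of $K$ only on spaces of sections.
To pass from sections to fibers, we linearize.

\subsection{Reminder on rational loop spaces \& unipotent local systems}

Write $\cD(\QQ)$ for the derived $\infty$-category of $\QQ$.
The functor below plays the role of the chain complex underlying Quillen's Lie model \cite{Quillen}.
We give a direct construction that makes the naturality we need evident.

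\begin{construction}\label{cons:lambda}
For a pointed simply connected space $Y$, let $C(Y)=\widetilde C_*(\Omega Y;\QQ)$.
The squaring map of $\Omega Y$ induces a natural endomorphism $t$ of $C(Y)$, making it a $\QQ[t]$-module.
By the Milnor--Moore and Poincar\'e--Birkhoff--Witt theorems \cite{MM}, symmetrization gives an isomorphism
\begin{equation*}
\bigoplus_{k\geq1}\operatorname{Sym}^k(\pi_*(\Omega Y)\otimes\QQ)\cong\widetilde H_*(\Omega Y;\QQ),
\end{equation*}
and $t$ acts by $2^k$ on the $k$-th summand.
Define $L(Y)$ to be the localization of $C(Y)$ at the prime ideal $(t-2)$.
Checking on homotopy groups, we see:
\begin{enumerate}[(1)]
\item The natural map $C(Y)\to L(Y)\oplus C(Y)[(t-2)^{-1}]$ is an equivalence.
So $L(Y)$ is a natural retract of $C_*(\Omega Y;\QQ)$.
\item The natural pointed map $\Omega Y\to\Omega^\infty C(Y)\to\Omega^\infty L(Y)$ is a rationalization.
So $\Omega Y_\QQ\simeq\Omega^\infty L(Y)$, and $L(Y)$ is concentrated in degrees $\geq1$.
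\end{enumerate}
We apply $L$ fiberwise to pointed local systems with simply connected fiber.
\end{construction}

\begin{notation}
Let $\cU\subset\Fun(B,\cD(\QQ))$ be the smallest stable subcategory that contains the constant object $\QQ$ and is closed under colimits.
It is closed under retracts.
Since $B$ is simply connected, an object concentrated in a single degree is constant.
So $\cU$ contains every object concentrated in finitely many degrees.
\end{notation}

The formula in the next proof is standard Morita theory; compare \cite{DGI}.

\begin{lemma}\label{lem:unipotent}
Let $M\in\cU$.
If $\Gamma(M)$ is concentrated in negative degrees, then so is $M_b$.
\end{lemma}

\begin{proof}
Let $R=\Gamma(\QQ)=C^*(B;\QQ)$, augmented by restriction to $b$.
There is a natural map
\begin{equation*}
\Gamma(M)\otimes_R\QQ\to M_b,
\end{equation*}
which is an equivalence for $M=\QQ$.
Both sides preserve colimits because $B$ is finite, so it is an equivalence for all $M\in\cU$.

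Let $\overline R$ be the cofiber of the unit $\QQ\to R$; it is concentrated in degrees $\leq-2$.
The bar construction gives an exhaustive increasing filtration of $\Gamma(M)\otimes_R\QQ$ with graded pieces $\Gamma(M)\otimes(\Sigma\overline R)^{\otimes k}$ for $k\geq0$.
Each of these is concentrated in negative degrees.
\end{proof}

\subsection{Proof of the Approximation Theorem}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
We define pointed local systems $K^0\to K^1\to\cdots$ over $Y$, starting with $K^0=*$.
Given $K^r$, let $F^r$ be the fiber of $K^r\to Y$.
Let $W^r$ be the wedge of one copy of $\Sph{n}$ for each $n\geq1$ and each element of $\pi_n\Gamma(F^r)$.
Choosing representatives gives a map from the constant local system $W^r$ to $F^r$.
Define $K^{r+1}$ to be the cofiber of $W^r\to F^r\to K^r$.
The canonical nullhomotopy of $F^r\to Y$ extends $K^r\to Y$ over $K^{r+1}$.
By construction, $\pi_n\Gamma(F^r)\to\pi_n\Gamma(F^{r+1})$ is trivial for all $n\geq1$.

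Set $K=\colim_rK^r$.
By Proposition \ref{prop:cells}, $K_b$ is simply connected and $\Omega K\simeq\colim_r\Omega K^r$ is locally finite.
Since $\Gamma$ preserves filtered colimits, the fiber $F$ of $K\to Y$ satisfies $\pi_n\Gamma(F)=0$ for $n\geq1$.
Thus
\begin{equation*}
\pi_n\Gamma(K)\to\pi_n\Gamma(Y)
\end{equation*}
is bijective for $n\geq2$ and injective for $n=1$.
By Recollection \ref{rec:rational}, the same holds for $\pi_n\Gamma(K_\QQ)\to\pi_n\Gamma(Y_\QQ)$.
By Construction \ref{cons:lambda}(2), the map $\pi_n\Gamma(L(K))\to\pi_n\Gamma(L(Y))$ is therefore bijective for $n\geq1$ and injective for $n=0$.
Writing $M$ for the fiber of $L(K)\to L(Y)$, this says that $\Gamma(M)$ is concentrated in negative degrees.

Next we check that $M\in\cU$.
By hypothesis, $L(Y)$ is concentrated in finitely many degrees, so $L(Y)\in\cU$.
Since $\Omega K$ is locally finite, $C_*(\Omega K;\QQ)$ is a filtered colimit of objects concentrated in finitely many degrees.
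So it lies in $\cU$, as does its retract $L(K)$.

Lemma \ref{lem:unipotent} now shows that $M_b$ is concentrated in negative degrees.
But $M_b$ is the fiber of a map between complexes concentrated in degrees $\geq1$, so it is also concentrated in degrees $\geq0$.
Hence $M_b\simeq0$, and $K_b\to Y_b$ is a rational equivalence.
\end{proof}

\section{The exponent theorems}\label{sec:exponents}

We now combine \S\S\ref{sec:locfin} and \ref{sec:approx} to prove the Monodromy Theorem, and apply it to elliptic complexes.
The converse implications in Theorem \ref{intro:main} are proven in \S\ref{subsec:hyperbolic}.

\subsection{The Monodromy Theorem}

Theorem \ref{intro:monodromy} is the case $Z=\Sph{0}$ of the following.

\begin{theorem}[Monodromy Theorem]\label{thm:monodromy}
Let $Y\in\Loc(B)_*$ have simply connected fiber, and assume that $\pi_n(Y_b)\otimes\QQ=0$ for $n\gg0$.
Then for every pointed map $f\colon A\to Y_b$ from a connected finite space, the orbit map $o_f\colon\Omega B\to\Map_*(A,Y_b)$ is bounded.
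\end{theorem}

\begin{proof}
Since $Y_b$ is simply connected, $f$ factors through the quotient of $A$ by its $1$-skeleton.
By naturality of orbit maps, we may therefore assume that $A$ is simply connected.

Choose $K\to Y$ as in Theorem \ref{thm:approx}.
The fiber of $K_b\to Y_b$ is connected and has torsion homotopy groups.
So if $Q$ is the universal cover of $A\times_{Y_b}K_b$, then $Q\to A$ is a rational equivalence of simply connected spaces.
In particular, $H_*(Q;\QQ)$ is finite-dimensional.
Hence $Q$ receives a rational equivalence from a simply connected finite complex $A'$ \cite[Theorem 9.11]{FHT}.
We obtain a rational equivalence $j\colon A'\to A$ and a lift $f'\colon A'\to K_b$ of $fj$.

The orbit map $o_{f'}$ is bounded by Proposition \ref{prop:locfinmonodromy}.
The map $j^*\circ o_f\simeq o_{fj}$ factors through $o_{f'}$, so it is bounded too.
The fiber of $j^*$ is bounded by Lemma \ref{lem:source}, so $o_f$ is bounded by Remark \ref{rem:formal}.
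\end{proof}

\subsection{Consequences for elliptic complexes}

For a pointed simply connected finite complex $X$, write $\aut_*(X)$ for the identity component of $\Map_*(X,X)$.
Evaluation at the basepoint gives a fiber sequence
\begin{equation}\label{eq:evaluation}
\Omega X\xrightarrow{\ \partial\ }\aut_*(X)\longrightarrow\aut(X)\longrightarrow X.
\end{equation}

\begin{corollary}\label{cor:boundary}
If $X$ is elliptic, then $\partial\colon\Omega X\to\aut_*(X)$ is bounded.
\end{corollary}

\begin{proof}
Take $B=X$, and let $Y$ be the pointed local system $x\mapsto(X,x)$.
The local system $\Map_*(X,Y)$ classifies the evaluation fibration $\Map(X,X)\to X$, so $\partial$ is the orbit map of $\mathrm{id}_X$.
Apply Theorem \ref{thm:monodromy}.
\end{proof}

\begin{corollary}\label{cor:lift}
Let $X$ be elliptic.
There are integers $e$ and $N$ such that, for every prime $p$, the $p^e$-th power map on $\Omega^NX_{(p)}$ lifts to $\Omega^N\aut(X)_{(p)}$.
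\end{corollary}

\begin{proof}
The homotopy groups of $X$ are finite in high degrees.
By induction over the cells of $X$, so are those of $\aut_*(X)$.
Choose $N$ so large that the spaces
\begin{equation*}
V=\Omega^NX_{(p)}\qquad\text{and}\qquad V'=\Omega^{N-1}\aut_*(X)_{(p)}
\end{equation*}
have finite homotopy groups for every $p$, and that $e$ and $N-1$ witness the boundedness of $\partial$ for some $e$.

Let $u\colon V\to V'$ be the $p^e$-th power map followed by $\Omega^{N-1}\partial$.
Write $V$ as the union of an increasing sequence of pointed finite complexes $Z_k$.
By boundedness, $u$ is null on each $Z_k$.
The groups $[\Sigma Z_k,V']$ are finite, so their $\lim^1$ vanishes, and the Milnor sequence shows that $u$ is null.
The claim now follows from \eqref{eq:evaluation}.
\end{proof}

\begin{corollary}\label{cor:components}
Let $X$, $e$, and $N$ be as in Corollary \ref{cor:lift}, and let $f\colon A\to X$ be a map from a finite complex of dimension $d$.
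For every prime $p$ and $n\geq N+3$, there is a homomorphism
\begin{equation*}
\pi_n(\Map(A,X),*)_{(p)}\to\pi_n(\Map(A,X),f)_{(p)}
\end{equation*}
whose kernel and cokernel are annihilated by $p^{2e(d+1)}$.
\end{corollary}

\begin{proof}
Evaluation at varying points of $X$ maps the constant local system $\Omega^N\aut(X)_{(p)}$ to the local system $E\colon x\mapsto\Omega^N(X_{(p)},x)$.
Precomposing with the lift from Corollary \ref{cor:lift} gives a pointed map from the constant local system $\Omega^NX_{(p)}$ to $E$.
On the fiber over the basepoint, this is the $p^e$-th power map.
So the positive homotopy groups of its homotopy fiber are annihilated by $p^{2e}$.

Pulling back along $f$ and taking sections gives a map
\begin{equation*}
\Omega^N(\Map(A,X_{(p)}),*)\to\Omega^N(\Map(A,X_{(p)}),f).
\end{equation*}
By induction over the skeleta of $A$, the homotopy groups of its fiber in degrees $\geq2$ are annihilated by $p^{2e(d+1)}$.
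Now use the long exact sequence.
\end{proof}

\subsection{Hyperbolic complexes \& the proof of Theorem \ref{intro:main}}\label{subsec:hyperbolic}

\begin{recollection}\label{rec:hyperbolic}
Let $X$ be a simply connected finite complex.
\begin{enumerate}[(1)]
\item The sum of the solvable ideals of the Lie algebra $\pi_*(\Omega X)\otimes\QQ$ is finite-dimensional \cite{FHJLT}.
In particular, its center is finite-dimensional.
\item The Goodwillie tower of $\Sigma^\infty\Omega X$ has layers $(\Sigma^{-1}\Sigma^\infty X)^{\wedge k}$, and the connectivity of the map to the $k$-th stage tends to infinity \cite{Arone,AK}.
So $\Sigma^\infty\Omega X$ admits arbitrarily highly connected maps to finite spectra.
\item For $p$ odd and $k\geq1$, there is a $p$-primary torsion class in $\pi_*(\Sph{2k+1})$ whose stabilization has order $p^k$ \cite{Gray}.
\end{enumerate}
\end{recollection}

\begin{prop}\label{prop:hyperbolic}
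Let $X$ be hyperbolic and let $k\geq1$.
For all but finitely many primes $p$, there are classes $\gamma,\beta\in\pi_*(X)$ such that $\gamma$ is $p$-primary torsion and the Whitehead product $[\gamma,\beta]$ has order at least $p^k$.
\end{prop}

\begin{proof}
We work with Samelson products in $\Omega X$.
By Recollection \ref{rec:hyperbolic}(1), there are $u\in\pi_m(\Omega X)$ and $v\in\pi_r(\Omega X)$, with $m\geq2k+1$, such that $\langle u,v\rangle$ has infinite order.
The rational Hurewicz image of $\langle u,v\rangle$ is nonzero \cite{MM}.
By Recollection \ref{rec:hyperbolic}(2), it remains nonzero in some finite spectrum.
Every rational cohomology class of a finite spectrum has a nonzero multiple that comes from stable cohomotopy.
So there is a map
\begin{equation*}
\phi\colon\Sigma^\infty\Omega X\to\Sigma^\infty\Sph{m+r}
\end{equation*}
whose composite with $\langle u,v\rangle$ has degree $d\neq0$.

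Let $p$ be an odd prime not dividing $d$.
Suspending the class of Recollection \ref{rec:hyperbolic}(3), we get a $p$-primary torsion class $\theta\in\pi_*(\Sph{m})$ with stable order $p^k$.
By naturality of Samelson products,
\begin{equation*}
\langle u\circ\theta,v\rangle=\langle u,v\rangle\circ(\theta\wedge\mathrm{id}_{\Sph{r}}).
\end{equation*}
The map $\phi$ carries this class to $\pm d\theta$, which has order $p^k$.
Take $\gamma$ and $\beta$ to be the adjoints of $u\circ\theta$ and $v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:main}]
Assume that $X$ is elliptic.
By \eqref{eq:evaluation}, $G_n(X)$ is the kernel of $\partial_*\colon\pi_n(X)\to\pi_{n-1}\aut_*(X)$.
So Corollary \ref{cor:boundary} gives integers $e$ and $N$ such that
\begin{equation*}
p^e\pi_n(X)_{(p)}\subset G_n(X)_{(p)}
\end{equation*}
for all primes $p$ and all $n\geq N$.
This is the bound in (2) in degrees $\geq N$.
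A Whitehead product of degree $\geq2N$ has a factor of degree $\geq N$.
Whitehead products are bilinear and vanish on Gottlieb classes, so we get the bound in (3) in degrees $\geq2N$.
Only finitely many degrees remain, and in each of them the groups in question are finitely generated.
Increasing $e$ therefore proves (2) and (3).

Now assume that $X$ is hyperbolic, and let $e\geq0$.
Choose $p$, $\gamma$, and $\beta$ as in Proposition \ref{prop:hyperbolic} with $k=e+1$.
Then $[\gamma,\beta]$ is $p$-primary torsion and is not annihilated by $p^e$, so (3) fails.
Since $[p^e\gamma,\beta]\neq0$, the class $p^e\gamma$ is not a Gottlieb class, so (2) fails as well.
\end{proof}

\end{document}
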